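# The empirical spectral process of sample covariance matrices with arbitrary dispersions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_n(x)$ be the number of eigenvalues of a sample covariance matrix below $x$, minus the number predicted by the Marchenko–Pastur (MP) equation. Every centered linear spectral statistic (LSS) is an integral against $G_n$. We describe $G_n$ itself, assuming independent entries with bounded fourth moments and nothing about the population covariance matrix or the ratio $p/n$. At every $x>0$, the variable $G_n(x)$ lies within a constant Wasserstein distance of a centered Gaussian variable with an explicit variance. Hence the expected spectral distribution is always within $C/p$ of the MP law, and a central limit theorem (CLT) holds exactly when that variance diverges. We also prove that $\sup_x|G_n(x)|\le(\pi^{-1}\sqrt{2/\beta}+o(1))\log\min(p,n)$ with high probability, where $\beta=1$ for real and $\beta=2$ for complex data. The constant is attained whenever $p/n$ and the population spectral distribution have nondegenerate limits. The proofs rest on a local law with no logarithmic loss and no regularity condition.

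*MSC:* Primary 60B20; secondary 60F05.
*Keywords:* Empirical spectral distribution, linear spectral statistic, convergence rate, eigenvalue rigidity, Stieltjes transform.

## 1. Introduction

Let $B=n^{-1}TXX^*T^*$, where $X$ has $n$ columns and independent standardized entries, and $\Sigma=TT^*$ is the $p\times p$ population covariance matrix. The empirical spectral distribution $F^B$ is approximated by a deterministic law $F^{c_n,H_n}$. The error is the process
$$G_n(x)=p\,[F^B(x)-F^{c_n,H_n}(x)].$$

Bai and Silverstein (2004) noted that $G_n$ should not converge as a process. They proved instead a CLT for $\int f\,dG_n$, with $f$ analytic and $\|\Sigma\|$ bounded. Since factor models and strong signals violate the norm bound, Liu, Hu, Bai and Song (2022, 2023) extended that theorem to a fixed number of diverging spikes. Yin (2026) treated unbounded norms by rescaling $B$. These results concern smooth averages of $G_n$. Three questions about $G_n$ itself have been answered only for special models.

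- ***Rate of convergence.*** The rate $1/n$ has long been expected (Bai, 1999). For $\Sigma=I$, Bai, Miao and Yao (2003) obtained $n^{-1/2}$ for $\mathbb EF^B$, and Götze and Tikhomirov (2014) reached $1/n$ under eight moments. For general bounded $\Sigma$, Bai, Hu and Zhou (2012) obtained $n^{-1/2}$. The local laws of Knowles and Yin (2017) give $n^{-1+\varepsilon}$ when all moments are finite and the limiting density is regular.

- ***Gaussian fluctuations.*** The CLT for eigenvalue counts goes back to Costin and Lebowitz (1995) and Gustavsson (2005). Su (2006) proved it for complex Wishart matrices with $\Sigma=I$. See Dallaporta and Vu (2011) for non-Gaussian entries, and Landon, Lopatto and Sosoe (2021) for Wigner-type matrices.

- ***The largest deviation.*** Claeys, Fahs, Lambert and Webb (2021) found the leading order of the maximum of the centered counting function for unitary ensembles. Bourgade, Lopatto and Zeitouni (2023) found it in the bulk for $\beta$-ensembles and for Wigner matrices with stretched exponential tails.

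For a general $\Sigma$, the law $F^{c_n,H_n}$ may have a growing number of components, cusps and nearly closed gaps, spread over arbitrarily many orders of magnitude. The stability assumptions behind the usual local laws then fail.

This paper answers the three questions for every $\Sigma$, under a fourth moment bound. First, we give a Gaussian approximation of $G_n(x)$ whose error is bounded uniformly in $n,p,\Sigma$ and $x$. One variance formula covers the bulk, edges, cusps and spikes. Second, we find the exact rate in the MP theorem, including its constant. Third, we prove a local law with bounded exponential moments for an arbitrary additive deformation. To our knowledge these results are new for general $\Sigma$ even when the data are Gaussian.

We use Sylvester's law of inertia to pass to an additive model. We then add the observations one at a time, while moving the spectral parameter along a characteristic. Sample-by-sample interpolation was used by Cheng and Montanari (2024). Characteristics were used for local laws by Huang and Landon (2019), von Soosten and Warzel (2019), and Ma and Misiakiewicz (2026). The main new ingredient is Lemma 5.3, which shows that the noise in the recursion is small precisely when its damping is weak. The lower bound on the maximum follows the multiscale second moment method of Kistler (2015).

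Section 2 contains notation and assumptions, Section 3 the main results, and Section 4 applications. The proofs are in Section 5, with two deterministic calculations deferred to the Appendix.

## 2. Notation and assumptions

We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\Im W=(W-W^*)/2i$. The distance $\mathcal W_1$ is the supremum of differences of expectations over 1-Lipschitz functions. Let $T\ne0$ be a deterministic $p\times p'$ matrix, and let $X=(x_{ij})$ be $p'\times n$.

**Assumption 1.** The $x_{ij}$ are independent, with $\mathbb Ex_{ij}=0$, $\mathbb E|x_{ij}|^2=1$ and $\mathbb E|x_{ij}|^4\le\kappa$.

**Assumption 2.** Either $T$ and $X$ are real ($\beta=1$), or $\mathbb Ex_{ij}^2=0$ for all $i,j$ ($\beta=2$).

Both assumptions are in force throughout. Constants, including those in $O(\cdot)$, $\lesssim$ and $\asymp$, depend only on $\kappa$ and on any subscripts shown.

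Let $\tau_1,\dots,\tau_p$ be the eigenvalues of $\Sigma$. Put $H_n=F^\Sigma$, $c_n=p/n$ and $d=\min(\operatorname{rank}\Sigma,n)$. For $z\in\mathbb C^+$, let $\underline m(z)$ be the unique solution in $\mathbb C^+$ of
$$z=\Xi_n(m):=-\frac1m+\frac1n\sum_{i=1}^p\frac{\tau_i}{1+\tau_im}.$$
Then $\underline m$ is the Stieltjes transform of $(1-c_n)\delta_0+c_nF^{c_n,H_n}$ (Silverstein, 1995). The law $F^{c_n,H_n}$ has mass $1-d/p$ at zero and a continuous density on $(0,\infty)$. The function $\underline m$ extends continuously to $(0,\infty)$, and is analytic near points where $\Im\underline m>0$ (Silverstein and Choi, 1995). For $x>0$ define
$$\mathcal N_n(x)=\frac{n\,(\Im\underline m(x))^2}{|\underline m'(x)|},\qquad \varsigma_n^2(x)=\frac{\log(1+\mathcal N_n(x))}{\beta\pi^2},$$
with $\mathcal N_n(x)=0$ when $\Im\underline m(x)=0$.

## 3. Main results

**Theorem 3.1.** *For all $n,p,T$ and $x>0$,*
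$$\mathcal W_1\big(G_n(x),\,N(0,\varsigma_n^2(x))\big)\le C,\qquad \big|\sqrt{\operatorname{Var}G_n(x)}-\varsigma_n(x)\big|\le C.$$
*In particular,*
$$\sup_x\big|\mathbb EF^B(x)-F^{c_n,H_n}(x)\big|\le C/p,$$
*and $G_n(x_n)/\varsigma_n(x_n)\stackrel d\to N(0,1)$ along any sequence of models and points with $\mathcal N_n(x_n)\to\infty$.*

**Remark 3.1.** The condition $\mathcal N_n(x_n)\to\infty$ is also necessary. Otherwise, along a subsequence, the count is an integer with bounded variance. It then has an atom of mass bounded below, so no normalization has a continuous limit.

**Remark 3.2.** For $\Sigma=I$ and $x$ between the edges $e_\pm=(1\pm\sqrt{c_n})^2$,
$$\mathcal N_n(x)=\frac{n\,[(e_+-x)(x-e_-)]^{3/2}}{4\sqrt{c_n}\,x}.$$
This is comparable to the predicted number of eigenvalues between $x$ and the nearer edge. In general $\mathcal N_n(x)\le2d$.

**Theorem 3.2.** *(i) For every $\varepsilon>0$ and all $n,p,T$,*
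$$\mathbb P\Big(\sup_x|G_n(x)|>\frac{1+\varepsilon}\pi\sqrt{\frac2\beta}\,\log d\Big)\le C_\varepsilon d^{-\varepsilon}.$$

*(ii) Suppose that $p/n\to c\in(0,\infty)$ and that $H_n$ converges weakly to a probability measure $H\neq\delta_0$. Then*
$$\frac p{\log n}\,\sup_x\big|F^B(x)-F^{c_n,H_n}(x)\big|\longrightarrow\frac1\pi\sqrt{\frac2\beta}\quad\text{in probability}.$$

Part (ii) allows unbounded $\Sigma$, and $H$ need not have any moments.

**Remark 3.3.** The exponent four in Assumption 1 cannot be lowered. For regularly varying tails of index below four, arbitrarily many eigenvalues leave the limiting support (Auffinger, Ben Arous and Péché, 2009), so Theorem 3.1 fails there. An unknown population mean is harmless, because subtracting the sample mean changes $G_n$ by at most one.

Both theorems rest on a local law. For a Hermitian $p\times p$ matrix $A$, an integer $k\ge0$ and $z\in\mathbb C^+$, the equation
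$$s=\operatorname{tr}\Big(A+\frac k{1+s}-z\Big)^{-1}\tag{3.1}$$
has a unique solution $s_k(z)\in\mathbb C^+$. It is the Stieltjes transform of a compactly supported measure $\nu_k$ of mass $p$ (Marchenko and Pastur, 1967; Silverstein and Bai, 1995).

**Theorem 3.3.** *Let $A$ be Hermitian and let $V$ be $p'\times p$ with $V^*V=I$, both deterministic, and real if $\beta=1$. For all $t>0$ and $z\in\mathbb C^+$,*
$$\mathbb E\exp\Big(t\,\Im z\,\big|\operatorname{tr}(A+V^*XX^*V-z)^{-1}-s_n(z)\big|\Big)\le C_t.$$

## 4. Application

**Linear spectral statistics.** A function $f$ of bounded variation is a constant plus a mixture of indicators of half-lines, with total weight $\mathrm{TV}(f)$. Hence, for every $\Sigma$,
$$\Big|\mathbb E\int f\,dG_n\Big|\le C\,\mathrm{TV}(f).$$
With probability at least $1-C_\varepsilon d^{-\varepsilon}$, all such $f$ simultaneously satisfy
$$\Big|\int f\,dG_n\Big|\le\frac{1+\varepsilon}{\pi}\sqrt{2/\beta}\;\mathrm{TV}(f)\log d.$$
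These bounds complement the CLTs for analytic $f$ and do not imply them.

**Individual eigenvalues.** Let $\lambda_1\ge\dots\ge\lambda_p$ be the eigenvalues of $B$. The event $\lambda_i\le x$ is the event $pF^B(x)\ge p-i+1$. The Kolmogorov distance to $N(0,1)$ is at most a constant times the square root of $\mathcal W_1$. Therefore, when $\varsigma_n(x)>0$,
$$\max_i\Big|\mathbb P(\lambda_i\le x)-\Phi\Big(\frac{i-1-p[1-F^{c_n,H_n}(x)]}{\varsigma_n(x)}\Big)\Big|\le C\varsigma_n(x)^{-1/2}.$$

**Testing a population spectrum.** Suppose $\Sigma$ is nonsingular, and consider the hypothesis $F^\Sigma=H^0$ for a given $H^0$. Reject when
$$p\sup_x|F^B(x)-F^{c_n,H^0}(x)|>q_\varepsilon:=\frac{1+\varepsilon}{\pi}\sqrt{2/\beta}\,\log d.$$
By Theorem 3.2(i), the size is at most $C_\varepsilon d^{-\varepsilon}$. The power is at least $1-C_\varepsilon d^{-\varepsilon}$ whenever $p\sup_x|F^{c_n,H_n}-F^{c_n,H^0}|>2q_\varepsilon$. The threshold involves neither the fourth moments nor the population eigenvectors, and either hypothesis may contain any number of spikes of any size.

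## 5. Technical proofs

### 5.1. Reduction to an additive model

Deleting the zero eigenvalues of $\Sigma$ changes neither $\underline m$ nor $G_n$. By the singular value decomposition, we may assume that $\Sigma$ is diagonal and positive definite and that $T=\Sigma^{1/2}V^*$ with $V^*V=I$. Let $r_1,\dots,r_n$ be the columns of $V^*X$, let $\mathbb E_k$ denote expectation given $r_1,\dots,r_k$, and put
$$M_k=A+\sum_{j\le k}r_jr_j^*.$$
For $x>0$ take $A=-nx\Sigma^{-1}$. Then $B-x=n^{-1}\Sigma^{1/2}M_n\Sigma^{1/2}$, and we claim that
$$G_n(x)=\#\{\text{eigenvalues of }M_n\text{ in }(-\infty,0]\}-\nu_n((-\infty,0]),\qquad \nu_n(\{0\})=0.\tag{5.1}$$

For the random term this is Sylvester's law. For the deterministic term, replace $(\Sigma,n)$ by $(\Sigma\otimes I_l,nl)$, take Gaussian entries and let $l\to\infty$. The spectral distributions of $B$ and $M_{nl}/l$ converge to $F^{c_n,H_n}$ and $\nu_n/p$, by the theorems cited above. Adding $\pm\varepsilon I$ to $A$ is bracketed by changes of $x$ that vanish with $\varepsilon$. Sylvester's law and the continuity of $F^{c_n,H_n}$ at $x$ now give (5.1).

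In Sections 5.2 and 5.3, $A$ is arbitrary.

### 5.2. Some primary definitions and lemmas

Let $\mathcal DW$ be the diagonal of $VWV^*$, viewed as a vector. Thus $|\mathcal DW|\le\|W\|_F$.

**Lemma 5.1.** *Let $r=r_j$, and let $W,W'$ be deterministic. Then $r^*Wr-\operatorname{tr}W=\chi_1+\chi_2$, where $\mathbb E|\chi_1|^2\lesssim|\mathcal DW|^2$ and $\mathbb E|\chi_2|^4\lesssim\|W\|_F^4$. If $W'$ is symmetric when $\beta=1$, then*
$$\mathbb E(r^*Wr-\operatorname{tr}W)(r^*W'r-\operatorname{tr}W')=\tfrac2\beta\operatorname{tr}WW'+O(|\mathcal DW||\mathcal DW'|).$$
*Also $\mathbb E|v^*r|^4\lesssim|v|^4$ for every vector $v$.*

*Proof.* Take $\chi_1,\chi_2$ to be the centered diagonal and off-diagonal parts of the quadratic form in the entries of $X$. The bound on $\chi_2$ is Burkholder's inequality in $L^4$. The other statements follow by expansion. ∎

**Lemma 5.2** (Pinelis, 1994, Theorem 3.4). *Let $Z_k$ be a martingale in a Euclidean space, with $Z_0=0$. Suppose its increments are bounded by $a$ and the sum of their conditional second moments is at most $v$. Then for all $t,u>0$,*
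$$\mathbb P(\max_k|Z_k|\ge u)\le2\exp(-tu+va^{-2}e^{ta}).$$

**The characteristic.** Fix $z\in\mathbb C^+$. Put
$$s=s_n(z),\qquad b=\frac1{1+s},\qquad\gamma=-\Im b=|b|^2\Im s,\qquad\sin\theta=\frac\gamma{|b|}.$$
For $0\le k\le n$ define
$$z_k=z-(n-k)b,\qquad\eta_k=\Im z_k,\qquad\ell_k=\eta_k/\gamma,\qquad N_k=\eta_k\Im s=\ell_k\sin^2\theta.$$
Then $\ell_{k+1}=\ell_k-1$ and $N_0\le p$. By (3.1), $s_k(z_k)=s$, so each initial segment of a characteristic is again a characteristic. Set
$$R_k=(M_k-z_k)^{-1},\qquad y(k,\zeta)=\Im\zeta\,\big[\operatorname{tr}(M_k-\zeta)^{-1}-s_k(\zeta)\big],\qquad y_k=y(k,z_k).$$
Note that $y_0=0$ and $|y|\le2p$. Since $R_kR_k^*=\Im R_k/\eta_k$,
$$\|bR_k\|\le\frac{|b|}{\eta_k}=\frac1{\sqrt{\ell_kN_k}}\le\frac1{N_k},\qquad\varphi_k:=\|bR_k\|_F^2=\frac{1+\Im y_k/N_k}{\ell_k}.\tag{5.2}$$

Further, let
$$D_k=|\mathcal D(bR_k)|^2,\qquad u_k=b^2\operatorname{tr}R_k^2,\qquad S_k=1-ku_0,\qquad\bar u_k=u_0/S_k.$$
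Differentiating (3.1) gives $\bar u_k=b^2s_k'(z_k)$. Let $y_k^\sharp$ be the average of $|y(k,\zeta)|$ over the circle $|\zeta-z_k|=\eta_k/2$. Cauchy's formula gives
$$|y_k|\le2y_k^\sharp,\qquad|u_k-\bar u_k|\le4y^\sharp_k/(\ell_kN_k).\tag{5.3}$$

We consider only characteristics with $N_n\ge1$. Then $\ell_k\asymp\ell_{k+1}$, and $\sum_{j<k}\ell_j^{-1}N_j^{-a}\le C_aN_k^{-a}$ for $a>0$. From $|u_0|\le1/\ell_0$ we get $\Re S_k\ge\ell_k/\ell_0$ and $|\bar u_k|\le1/\ell_k$. As $S_{k+1}=S_k(1-\bar u_k)$,
$$\sum_{j<k}\frac1{\ell_j}=\log\frac{\ell_0}{\ell_k}+O(1),\qquad\sum_{j<k}\bar u_j=-\log S_k+O(1).\tag{5.4}$$

**One step.** When $k$ is fixed we drop it from the notation. Write $r=r_{k+1}$ and
$$\tilde R=(M_k-z_{k+1})^{-1},\qquad\Gamma=b\tilde R,\qquad\delta=r^*\Gamma r-bs,\qquad\bar\delta=\mathbb E_k\delta.$$
The identity $\Gamma-bR=\Gamma\, bR$ and (5.2) give
$$\begin{gathered}\|\Gamma-bR\|_F^2\lesssim\frac\varphi{\ell N},\qquad\bar\delta=\frac{by}\eta+O(\varphi),\\ \operatorname{tr}\Gamma^2=u+O(\varphi/N),\qquad\|\Gamma\|_F^2=\varphi+O(\varphi/N).\end{gathered}\tag{5.5}$$
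Since $1+\delta=b(1+r^*\tilde Rr)$ and $\Im(r^*\tilde Rr)=\eta_{k+1}|\tilde Rr|^2$, the rank-one formula gives
$$bR_{k+1}=\Gamma-Q,\qquad Q=\frac{\Gamma rr^*\Gamma}{1+\delta},\qquad\|Q\|\le\frac{|b|}{\eta_{k+1}}.\tag{5.6}$$
The last bound holds for every $r$. This is why no truncation is needed.

**Lemma 5.3.** *There are constants $\varepsilon_0\in(0,1)$ and $K_0\ge2$ with the following property. Suppose $N_{k+1}\ge K_0$ and $|y_k|\le\varepsilon_0N_k$. Put*
$$h_k=(1+|y_k|)/N_k,\qquad\rho_k=|1-\ell_ku_k|+h_k.$$
*Then $y_{k+1}=(1-\alpha_k)y_k+\xi_k$, where $\alpha_k$ depends only on $r_1,\dots,r_k$, $|\alpha_k|\le\frac12$, and*
$$\ell_k\alpha_k=1-\ell_ku_k+O(h_k),\qquad|\xi_k|\le C,\qquad|\mathbb E_k\xi_k|+\mathbb E_k|\xi_k|^2\lesssim\frac{\sqrt{\rho_k}}{\ell_k}+D_k.$$

*Proof.* We have $\varphi\le2/\ell$, $\rho\lesssim1$ and $|\bar\delta|\lesssim h$. Choose the constants so that $|\bar\delta|\le1/4$.

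The number $z_k+\ell b$ is real. Let $M=M_k-(z_k+\ell b)$ and $\ell'=\ell-1$, so that $R=(M+\ell b)^{-1}$ and $\tilde R=(M+\ell'b)^{-1}$. Put
$$W=\gamma M\tilde R^2,\qquad a=\gamma+\operatorname{tr}W,\qquad q=\frac{\gamma+r^*Wr}{1+\delta}.$$
We use the identities
$$\ell'b\tilde R^2=\tilde R-M\tilde R^2,\qquad\ell'\tilde R-\ell R=-M\tilde RR,\qquad s-1/b=-1.$$
Together with (5.6), they give $q=(\gamma-\eta_{k+1}\operatorname{tr}Q)/b$, hence $|q|\le2$, and
$$y_{k+1}-y_k=q-\gamma(1+\operatorname{tr}M\tilde RR)=q-a+\operatorname{tr}(W\,bR).\tag{5.7}$$

For real $\lambda$ we have $\gamma|\lambda|/|\lambda+\ell'b|^2=|\Im(b/(\lambda+\ell'b))|$. Therefore
$$\|W\|_F^2=\|\Im\Gamma\|_F^2=\tfrac12\big(\|\Gamma\|_F^2-\Re\operatorname{tr}\Gamma^2\big)\lesssim\rho/\ell.$$
In particular, $|\operatorname{tr}(W\,bR)|\lesssim\sqrt\rho/\ell$.

Next, $a=(\gamma/b)(1+\bar\delta-\ell'\operatorname{tr}\Gamma^2)$. Define
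$$\ell\alpha=1-\frac{\ell'\operatorname{tr}\Gamma^2}{1+\bar\delta},\qquad\bar q=\frac a{1+\bar\delta}=\frac\gamma b\,\ell\alpha.$$
Then $\alpha$ is as stated when $K_0$ is large, and $|\bar q|\lesssim\rho$. By (5.5),
$$\bar q-a=-\bar q\bar\delta=-\alpha y_k+O(\rho/\ell).$$

It remains to estimate $q-\bar q$, which is bounded. Let $\delta^\circ=\delta-\bar\delta$ and $\chi=r^*Wr-\operatorname{tr}W-\bar q\delta^\circ$. Then $\mathbb E_k\chi=0$, $\mathbb E_k|\chi|^2\lesssim\rho/\ell$, and
$$(1+\delta)(q-\bar q)=\chi,\qquad(1+\bar\delta)(q-\bar q)=\chi-(q-\bar q)\delta^\circ.$$
The first identity gives $|q-\bar q|\lesssim|\chi|+\mathbf 1\{|\delta^\circ|>\frac14\}$. By Lemma 5.1 and (5.5),
$$\mathbb E_k(1+|\delta^\circ|)\mathbf 1\{|\delta^\circ|>\tfrac14\}\lesssim D+\ell^{-2}.$$
Since $\ell^{-2}\le\rho/\ell$, it follows that $\mathbb E_k|q-\bar q|^2\lesssim\rho/\ell+D$. The second identity gives
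$$|\mathbb E_k(q-\bar q)|\lesssim\mathbb E_k|\chi\delta^\circ|+D+\ell^{-2}\lesssim\sqrt\rho/\ell+D.$$
Insert these bounds in (5.7). ∎

**Lemma 5.4.** *Let $N_n\ge K\ge K_0$. Let $k_1$ be the first $k$ with $|y_k|>\varepsilon_0\sqrt{KN_k}$, or $\infty$ if there is none. With probability at least $1-Ce^{-K^2/C}$,*
$$D_k\lesssim\frac1{\ell_0}+\frac1{\ell_k\sqrt{N_k}}\quad\text{for all }k<k_1\text{ with }N_k\ge K^8,\qquad\text{and}\qquad\sum_{k<k_1\wedge n}D_k\le C_1\log K.$$

*Proof.* For $k<k_1$ we have $\varphi\le2/\ell$ and $\mathbb E_k|\delta|^2\lesssim K/\ell$. Put $Q_0=\Gamma rr^*\Gamma$, so that $Q=Q_0-\delta Q$ and $\mathbb E_kQ_0=\Gamma^2$. The last part of Lemma 5.1 and the normality of $\Gamma$ give
$$\mathbb E_k|\mathcal DQ_0|^2\lesssim|\mathcal D(\Gamma\Gamma^*)|^2\le\|\Gamma\|^2\|\Gamma\|_F^2\lesssim\frac1{\ell^2N}.$$
By (5.6), it follows that $\mathbb E_k|\mathcal DQ|^2\lesssim K/(\ell^2N)$. Now
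$$bR_{k+1}-bR_k=-\Gamma^2\,bR+(\Gamma^2-Q_0)+\delta Q.$$
So the increment of $\mathcal D(bR_k)$ has conditional mean $O(K\ell^{-3/2}N^{-1/2})$, by Cauchy–Schwarz. Its centered part has size $O((\ell N)^{-1/2})$ and conditional second moment $O(K/(\ell^2N))$.

Up to time $k$, the means sum to $O(K(\ell_kN_k)^{-1/2})$ and the second moments to $O(K/(\ell_kN_k))$. Apply Lemma 5.2 to each range $N_*\le N_k<2N_*$, where $N_*=2^iK^8$. Outside an event of probability $2\exp(-N_*^{1/4}/C+CK)$, the martingale part is $O(N_k^{1/4}(\ell_kN_k)^{-1/2})$ throughout that range. Since $D_0\le1/\ell_0$, the first assertion follows by summing over $i$. For the second, use $D_k\le2/\ell_k$ when $N_k<K^8$. ∎

### 5.3. Proof of Theorem 3.3

Fix $t\ge1$ and let
$$\Lambda=\sup_{k\le n,\ \zeta\in\mathbb C^+}\mathbb Ee^{t|y(k,\zeta)|}.$$
This is finite because $|y|\le2p$. We first show that if $N_n\ge K\ge K_0$, then
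$$\mathbb P\Big(|y_n|>K\ \text{ or }\ \sum_{k<n}D_k>C_1\log K\Big)\le(C_t+\Lambda)e^{-8tK}.\tag{5.8}$$

*Step 1: stopping.* The weights
$$w_j=(3\ell_j)^{-1}(8K/N_j)^{1/2}\,\mathbf 1\{N_j\ge8K\}$$
have sum at most one. By Jensen's inequality,
$$\mathbb P\Big(\sum_jw_jy_j^\sharp>8K\Big)\le\Lambda e^{-8tK}.\tag{5.9}$$
Let $k_2$ be the first $k\le n$ at which one of the following occurs, or $\infty$ if none does:
$$k=k_1,\qquad\sum_{j\le k}w_jy_j^\sharp>8K,\qquad\sum_{j\le k\wedge(n-1)}D_j>C_1\log K.$$
For $j<k_2\wedge n$, Lemma 5.3 applies. Put $e_j=\ell_j|u_j-\bar u_j|+h_j$. Then $e_j\lesssim1$, and (5.3) gives $\sqrt{e_j}\lesssim(K/N_j)^{1/2}(1+y_j^\sharp/K)$. Use the first bound when $N_j<8K$ and the second otherwise. We obtain
$$\sum_{j<k_2\wedge n}\sqrt{e_j}/\ell_j\lesssim1.\tag{5.10}$$

*Step 2: the damping.* Put $L=\ell_0|1-\ell_0u_0|$ and $g_k=\ell_k/(\ell_k+L)$, which is nonincreasing in $k$. From $S_k=(1-\ell_0u_0)+\ell_ku_0$ and $|S_k|\ge\ell_k/\ell_0$ we get
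$$\ell_0|S_k|\asymp\ell_k+L,\qquad|1-\ell_k\bar u_k|=\frac L{\ell_0|S_k|}\lesssim\min(1,L/\ell_k).$$
Let $\Pi_k=\prod_{j<k}(1-\alpha_j)$. By (5.4) and (5.10),
$$|\Pi_k|\asymp\frac{\ell_k}{\ell_0|S_k|}\asymp g_k\qquad(k\le k_2\wedge n).$$
For each $m\le n$ we also have
$$\sum_{j<m}\frac{g_m}{g_j}\,\frac{\min(1,L/\ell_j)^{1/2}}{\ell_j}\lesssim1.\tag{5.11}$$
Indeed, $g_m/g_j\le1$ when $\ell_j\ge L$, and $g_m/g_j\le2\ell_m/\ell_j$ when $\ell_j<L$.

*Step 3: the noise.* For $k\le k_2\wedge n$ we have $y_k=\Pi_k\sum_{j<k}\xi_j/\Pi_{j+1}$. Fix $m\le n$ and consider
$$U_k=g_m\sum_{j<k\wedge k_2}\xi_j/\Pi_{j+1},\qquad k\le m.$$
Its increments are bounded. By Lemma 5.3, (5.10) and (5.11), their absolute conditional means and their conditional second moments sum to $O(\log K)$. Lemma 5.2 gives, for every $t'>0$,
$$\mathbb P(\max_{k\le m}|U_k|>u)\le2\exp(-t'u+C_{t'}\log K).$$
Moreover, $|y_k|\lesssim|U_k|$ when $k\le m\wedge k_2$ and $N_k\le2N_m$.

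For each $i\ge0$, take $m$ to be the last index with $N_m\ge2^iK$, if there is one, and take $u=\varepsilon_02^{i/2}K/C$. Choose $t'$ large in terms of $t$ and sum over $i$. Outside an event of probability $C_te^{-8tK}$, we get $|y_k|\le\varepsilon_0\sqrt{KN_k}$ for all $k\le k_2\wedge n$. The case $i=0$, where $m=n$, also gives $|y_n|\le K$ if $k_2\ge n$.

So the first stopping criterion is not the one that occurs. The other two are excluded by (5.9) and Lemma 5.4. This proves (5.8).

*Step 4: all $z$.* Let $z=E+i\eta$ and $K\ge K_0$. We claim that
$$\mathbb P(|y(n,z)|>4K)\le(C_t+\Lambda)e^{-8tK}.$$
This is trivial if $K\ge p$, and it follows from (5.8) if $\eta\Im s_n(z)\ge K$. Otherwise choose $z'=E+i\eta'$, with $\eta'>\eta$ and $\eta'\Im s_n(z')=K$.

Suppose $|y(n,z')|\le K$. For a Stieltjes transform $f$, the function $v\,\Im f(E+iv)$ is nondecreasing in $v$, and $|f'|\le\Im f/v$. On the segment $[z,z']$, the derivatives of the random and deterministic transforms are therefore at most $2K/v^2$ and $K/v^2$. Integration gives $|y(n,z)|\le4K$, which proves the claim.

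The same argument applies with any $k\le n$ in place of $n$. Integrating the tail bound yields
$$\Lambda\le e^{4tK_0}+(C_t+\Lambda)e^{-4tK_0}.$$
Hence $\Lambda\le C_t$. ∎

From now on, the right side of (5.8) may be replaced by $C_te^{-tK}$ for every $t>0$.

### 5.4. Proof of Theorem 3.1

Fix $x>0$, take $A=-nx\Sigma^{-1}$, and let $1\le K<p$. By (5.1) there is an $\eta>0$ such that the characteristic ending at $z=i\eta$ has $N_n=K$. Define
$$v_k=\frac1\beta\Big(\frac1{\ell_k}-\Re\bar u_k\Big)\in\Big[0,\frac2{\ell_k}\Big],\qquad\mathfrak e_k=D_k+\frac1{\ell_k\sqrt{N_k}}+\frac{(y_k^\sharp)^2}{\ell_kN_k},$$
and let $\mathcal E=K+|y_n|+\sum_{k<n}\mathfrak e_k$. Since $\ell_0/\ell_n=N_0/K\le\min(p,n+1)$ and $|S_n|\le2$, (5.4) gives
$$\sum_{k<n}v_k=\frac1\beta\log\frac{|S_n|\ell_0}{\ell_n}+O(1)\le\frac{\log d}\beta+C.\tag{5.12}$$

Let $\vartheta_k$ be the principal argument of $1+\delta$ at step $k$. Put $\vartheta_k^\circ=\vartheta_k-\mathbb E_k\vartheta_k$ and $Z=\sum_{k<n}\vartheta_k^\circ$.

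**Lemma 5.5.** *We have $|\pi G_n(x)+Z|\lesssim\mathcal E$ and*
$$|\mathbb E_k(\vartheta^\circ_k)^2-v_k|+\mathbb E_k|\vartheta_k^\circ|^3+v_k^{3/2}\lesssim\mathfrak e_k.$$
*Moreover, $\mathbb P(\mathcal E>CK)\le C_te^{-tK}$ for every $t$, with $C$ independent of $t$. If $K=1$, then $\mathbb E\mathcal E^2\le C$.*

*Proof.* For real $\lambda$, with the principal logarithm,
$$\Big|\pi\mathbf 1\{\lambda\le0\}+\Im\log(\lambda-i\eta)+\Re\frac\eta{\lambda-i\eta}\Big|\lesssim\frac{\eta^2}{\lambda^2+\eta^2}.$$
Integrate this against both measures in (5.1). With $\mathcal L_k=\operatorname{tr}\log(M_k-z_k)$, we get
$$\pi G_n(x)=-\Im\Big[\mathcal L_n-\int\log(\lambda-z)\,d\nu_n(\lambda)\Big]+O(K+|y_n|).$$
Next,
$$\int\log(\lambda-z)\,d\nu_n(\lambda)=\mathcal L_0+n\log(1+s)-nbs.$$
Indeed, both sides have $z$-derivative $-s$, and their difference vanishes at infinity.

In passing from $\mathcal L_k$ to $\mathcal L_{k+1}$, moving $z_k$ to $z_{k+1}$ contributes $-\operatorname{tr}\Gamma+\frac12\operatorname{tr}\Gamma^2+O(\varphi/N)$. Adding $rr^*$ contributes $\log(1+r^*\tilde Rr)$. Both $1+r^*\tilde Rr$ and $1+s$ have arguments in $[0,\pi)$, so the difference of their arguments is $\vartheta_k$. Consequently,
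$$\pi G_n(x)=-\sum_{k<n}\big(\vartheta_k-\Im\bar\delta_k+\tfrac12\Im u_k\big)+O(\mathcal E).\tag{5.13}$$
Here and below we use that $\varphi/N$, $\varphi^{3/2}$, $|\bar\delta|^2$, $|\varphi-1/\ell|$ and $|u-\bar u|$ are all $O(\mathfrak e_k)$. This follows from (5.2), (5.3) and (5.5).

Write $|\delta|_*=\min(|\delta|^2,|\delta|^3)$. Since $|\vartheta|\le\pi$,
$$\vartheta=\Im(\delta-\delta^2/2)+O(|\delta|_*),\qquad|\vartheta-\Im\delta|\lesssim\min(|\delta|,|\delta|^2),\qquad|\vartheta|^3\lesssim|\delta|_*.$$
In the decomposition of Lemma 5.1, $|\delta|_*\lesssim|\bar\delta|^2+|\chi_1|^2+|\chi_2|^3$. Thus $\mathbb E_k|\delta|_*\lesssim\mathfrak e_k$. The covariance formula of that lemma now gives
$$\mathbb E_k\vartheta=\Im\bar\delta-\beta^{-1}\Im u+O(\mathfrak e_k),\qquad\mathbb E_k(\vartheta^\circ)^2=\tfrac2\beta\|\Im\Gamma\|_F^2+O(\mathfrak e_k)=v_k+O(\mathfrak e_k).$$
This proves the moment estimates. The total drift in (5.13) is $(\frac1\beta-\frac12)\Im\sum_k\bar u_k+O(\mathcal E)$. By (5.4) and $\Re S_n>0$, its first term is $O(1)$. This proves the representation of $G_n(x)$.

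To bound $\mathcal E$, let
$$Y^2=\sum_k\frac{K\,(y_k^\sharp)^2}{2\ell_kN_k}.$$
The weights have sum at most one, and $v\mapsto\cosh(t\sqrt v)$ is convex. So Theorem 3.3 gives $\mathbb E\cosh(tY)\le C_t$. Since
$$\mathcal E\lesssim K+|y_n|+Y^2/K+\sum_kD_k,$$
the tail bound follows from (5.8). It is trivial for $K<K_0$.

Finally, let $K=1$ and $K'\ge K_0$. Apply (5.8) to the initial segment on which $N_k\ge K'$, and use $D_k\le\varphi_k$ for the remaining indices. This gives
$$\mathbb P\Big(\sum_kD_k>C\log K'+CY\Big)\le Ce^{-K'}.$$
Hence $\mathbb E\mathcal E^2\le C$. ∎

We now prove the theorem. If $p=1$, both $G_n$ and $\varsigma_n$ are bounded. Otherwise take $K=1$ and put $\mathcal V=\sum_kv_k$. By (5.12) and Lemma A.1,
$$\mathcal V=\pi^2\varsigma_n^2(x)+O(1).$$
Lemma 5.5 gives $\mathbb EZ^2=\mathcal V+O(1)$ and $\|\pi G_n(x)+Z\|_{L^2}\le C$. The variance statement follows.

Let $f$ be 1-Lipschitz and let $g$ be an independent standard normal variable. Set
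$$f_k(w)=\mathbb Ef\Big(w+g\,\big(1+\textstyle\sum_{j\ge k}v_j\big)^{1/2}\Big).$$
The second and third derivatives of $f_k$ are bounded by an absolute constant, and $f_k(w)=\mathbb Ef_{k+1}(w+g\sqrt{v_k})$. Put $Z_k=\sum_{j<k}\vartheta_j^\circ$. Taylor's formula and Lemma 5.5 give
$$|\mathbb Ef_{k+1}(Z_{k+1})-\mathbb Ef_k(Z_k)|\lesssim\mathbb E\mathfrak e_k.$$
Summing over $k$ yields $\mathcal W_1(Z,N(0,\mathcal V))\le C$, and hence the Wasserstein bound for $G_n(x)$. The bound on the mean extends to $x=0$ by right continuity. ∎

### 5.5. Proof of Theorem 3.2

Since $|\vartheta_k^\circ|\le2\pi$, Lemma 5.5 gives $\mathbb E_ke^{\pm t\vartheta_k^\circ}\le\exp(t^2v_k/2+C_t\mathfrak e_k)$. The associated exponential supermartingale shows that, for any deterministic set $\mathcal I$ of indices,
$$\mathbb P\Big(\Big|\sum_{k\in\mathcal I}\vartheta_k^\circ\Big|>u,\ \mathcal E\le CK\Big)\le2\exp\Big(-tu+\frac{t^2}2\sum_{k\in\mathcal I}v_k+C_tK\Big).\tag{5.14}$$

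*Proof of (i).* We may assume that $d$ is large. Take $K=\varepsilon_1\log d$, with $\varepsilon_1$ small in terms of $\varepsilon$. By Lemma 5.5, $\mathbb P(\mathcal E>CK)\le C_\varepsilon d^{-1-\varepsilon}$.

Let $a=(1+\varepsilon/2)\sqrt{2/\beta}$. Apply (5.14) to all indices, with $u=a\log d$ and $t=\beta a$. By (5.12), its right side is at most $C_\varepsilon d^{-1-\varepsilon}$. So the asserted bound, with $1$ subtracted from the threshold, fails at a given $x$ with probability at most $C_\varepsilon d^{-1-\varepsilon}$.

Choose $x_1,\dots,x_d>0$ with $pF^{c_n,H_n}(x_i)=p-d+i-\frac12$. Since $pF^B(0)\ge p-d$, monotonicity gives $\sup_x|G_n(x)|\le1+\max_i|G_n(x_i)|$. A union bound finishes the proof.

*Proof of (ii).* Here $d\asymp n$, so only the lower bound is needed. Constants may now depend on $c$ and $H$. Fix a large integer $J$, and let $K=\varepsilon_1\log n$ with $\varepsilon_1$ small in terms of $J$. Take a grid of $n$ equally spaced points in the interval $I$ of Lemma A.2.

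Write $j=n-k$, and consider times with $j\ge n^{1/J}$. By Lemma A.2, $\ell_k=j+O(K)$, $N_k\asymp j$ and $|\bar u_k|\lesssim1/n$. Use Theorem 3.3, and Lemma 5.4 on this initial segment with $\log^5n$ in place of $K$. With probability tending to one, at all grid points and all these times,
$$y_k^\sharp\le\log^2n,\qquad\mathfrak e_k\lesssim n^{-1}+j^{-3/2}.\tag{5.15}$$
In particular, $\mathbb E_k(\vartheta_k^\circ)^2=(\beta j)^{-1}+O(n^{-1}+j^{-3/2})$.

*Step 1: covariances.* Let $x,x'$ be grid points with $|x-x'|\ge n^{1/J-1}$, and mark the quantities belonging to $x'$ by a prime. Let $u_k^\times$ denote either $\operatorname{tr}(bR_k\,b'R_k')$ or $\operatorname{tr}(bR_k\,(b'R'_k)^*)$. In the second case, replace $\Gamma',Q',\delta'$ in the next two displays by their adjoints.

While (5.15) holds, we have $\|\Gamma\|\lesssim1/j$ and $\|\Gamma\|_F^2\lesssim1/j$, and likewise for $\Gamma'$. Hence
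$$u_k^\times=\operatorname{tr}\Gamma\Gamma'-\operatorname{tr}\Gamma^2\Gamma'-\operatorname{tr}\Gamma\Gamma'^2+O(j^{-3}),$$
$$u^\times_{k+1}=\operatorname{tr}\Gamma\Gamma'-\frac{r^*\Gamma\Gamma'\Gamma r}{1+\delta}-\frac{r^*\Gamma'\Gamma\Gamma'r}{1+\delta'}+\frac{(r^*\Gamma\Gamma'r)(r^*\Gamma'\Gamma r)}{(1+\delta)(1+\delta')}.$$
By (5.6), each fraction is $O(j^{-2})$ for every $r$. After multiplication by $j^2$, it is a function of variables such as $\delta$, $j\,r^*\Gamma\Gamma'r$ and $j^2r^*\Gamma\Gamma'\Gamma r$. These variables have bounded conditional means and conditional variances $O(1/j)$, and $\bar\delta,\bar\delta'=O(j^{-1}\log^2n)$.

The function is smooth near the means and bounded on all attained values. Its first-order Taylor remainder is therefore at most a constant times the squared deviation from the means. Thus
$$\mathbb E_ku_{k+1}^\times=u_k^\times+(u_k^\times)^2+O(j^{-3}\log^2n).$$
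The centered increment is $O(j^{-2})$, with conditional variance $O(j^{-5})$. Stop when (5.15) fails and apply Lemma 5.2. With probability tending to one, the accumulated errors are $O(j^{-2}\log^2n)$ for all pairs and times.

The sequence $\bar u_k^\times=u_0^\times/(1-ku_0^\times)$ satisfies the same recursion with error $O(j^{-3})$. By (5.2),
$$|u_k^\times|+|\bar u_k^\times|\le2/j+O(j^{-2}\log^2n).$$
The discrete Gronwall inequality now gives
$$|u^\times_k-\bar u^\times_k|\lesssim\log^2n\,\Big(j^{-2}+\sum_{j<i\le n}i^{-3}(i/j)^2\Big)\lesssim j^{-2}\log^3n.$$

As in Lemma 5.5, the conditional covariance of $\vartheta_k$ and $\vartheta_k'$ equals $\frac2\beta\operatorname{tr}(\Im\Gamma\,\Im\Gamma')+O(\mathfrak e_k+\mathfrak e_k')$. The trace is bounded by the sum of the two values of $|u_k^\times|$, plus $O(j^{-2})$. By Lemma A.2,
$$|\mathbb E_k\vartheta^\circ_k(x)\vartheta_k^\circ(x')|\lesssim\frac1{n|x-x'|}+\frac1n+j^{-3/2}.\tag{5.16}$$

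*Step 2: exponential moments.* Consider the first time that (5.15) or (5.16) fails anywhere on the grid. From that time on, replace all $\vartheta_k^\circ(x)$ by independent $N(0,1/(\beta j))$ variables. This modification occurs with probability tending to zero.

For $3\le i\le J-2$, let $Z^i(x)$ be the sum of the increments with $n^{1-(i+1)/J}<j\le n^{1-i/J}$. Put $v=(\log n)/(\beta J)$. Let $t_i,t_i'$ be bounded numbers such that $t_it_i'=0$ unless $|x-x'|>n^{-(i-1)/J}$. In a block with $t_it_i'\neq0$, the bounds (5.16) sum to $o(1)$. Successive conditioning therefore gives, uniformly in $x,x'$,
$$\mathbb E\exp\sum_i\big(t_iZ^i(x)+t_i'Z^i(x')\big)=(1+o(1))\exp\Big(\frac v2\sum_i(t_i^2+t_i'^2)\Big).\tag{5.17}$$

*Step 3: the second moment.* Let $t=\sqrt{2\beta}$ and $\varepsilon_2=1/(2tJ^2)$. Define
$$\mathcal M(x)=\prod_{i=3}^{J-2}e^{tZ^i(x)-t^2v/2}\,\mathbf 1\{|Z^i(x)-tv|\le\varepsilon_2\log n\}.$$
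Use (5.17) at $t_i=t$, and at small perturbations of one $t_i$. Chernoff's bound then gives $\mathbb E\mathcal M(x)\to1$ uniformly.

If $|x-x'|>n^{-2/J}$, then (5.17) gives $\mathbb E\mathcal M(x)\mathcal M(x')\le1+o(1)$. Otherwise let $l\ge2$ be the largest integer $l\le J-1$ with $|x-x'|\le n^{-l/J}$. At most $l-1$ factors of $\mathcal M(x')$ have $i\le l+1$, and each is at most $n^{1/J+t\varepsilon_2}$. Applying (5.17) to everything else gives
$$\mathbb E\mathcal M(x)\mathcal M(x')\lesssim n^{(l-1)/J+1/(2J)}.$$
Such pairs form a proportion $O(n^{-l/J})$ of all pairs. Hence the grid average of $\mathcal M$ tends to one in $L^2$. With probability tending to one, some grid point satisfies
$$\sum_iZ^i(x)\ge(J-4)(tv-\varepsilon_2\log n)\ge\big(\sqrt{2/\beta}-C/J\big)\log n.$$

The indices omitted from the blocks have $\sum v_k\lesssim J^{-1}\log n$. Apply (5.14) to them with $t=\sqrt J$, and take a union bound over the grid. With probability tending to one, their contribution is $O(J^{-1/2}\log n)$ at every grid point, and $\mathcal E\le CK$ there. Lemma 5.5 now yields
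$$\pi\sup_x|G_n(x)|\ge\big(\sqrt{2/\beta}-CJ^{-1/2}-C\varepsilon_1\big)\log n$$
with probability tending to one. Since $J$ is arbitrarily large and $\varepsilon_1$ arbitrarily small, the proof is complete. ∎

## Appendix A. Some derivations and calculations

Take $A=-nx\Sigma^{-1}$ and $z=i\eta$. Regard $\omega=z_0$, $S=S_n$, $N=N_n$ and $\theta$ as functions of $\eta>0$. Put
$$P=|S|\,\Im\omega,\qquad\Theta=n|S|\sin^2\theta.$$
Then
$$\frac{|S_n|\ell_0}{\ell_n}=\frac P\eta=|S|+\frac\Theta N\ge1.\tag{A.1}$$

**Lemma A.1.** *We have $\mathcal N_n(x)\le2d$. If $N(\eta_1)=1$, then $P(\eta_1)/\eta_1\asymp1+\mathcal N_n(x)$.*

*Proof.* The function $\psi(\omega)=-n/(1+\operatorname{tr}(A-\omega)^{-1})$ maps $\mathbb C^+$ to itself. It has the form $-n+\int(\lambda-\omega)^{-1}d\mu(\lambda)$ for a positive measure $\mu$. Along our curve,
$$\omega-\psi(\omega)=i\eta,\qquad S=1-\psi'(\omega),\qquad\sin\theta=\Im\psi/|\psi|.$$
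In particular, $|d\omega|/\Im\omega=d\eta/P$.

Let $\phi=\arg(\lambda-\omega)^{-1}$ and $d\tilde\mu=|\lambda-\omega|^{-2}d\mu$. The mass of $\tilde\mu$ is $\Im\psi/\Im\omega\le1$. Therefore
$$\Re S\ge2\int\sin^2\phi\,d\tilde\mu,\qquad\Im S=-\int\sin2\phi\,d\tilde\mu,\qquad\psi''\,\Im\omega=2\int e^{3i\phi}\sin\phi\,d\tilde\mu.$$
As $|e^{3i\phi}-\cos\phi|\le3\sin\phi$, these relations give $|\psi''|\,\Im\omega\le4|S|$. Also $|\psi'|\,\Im\omega\le\Im\psi$. We conclude that
$$\Big|\frac{dP}{d\eta}\Big|\le5,\qquad\Big|\frac{d\log f}{d\eta}\Big|\le\frac CP\quad\text{for }f=|S|,\ \sin\theta,\ \Im\omega,\ \Theta.\tag{A.2}$$

Now consider $\eta=0$. The substitution $\omega=nxm$ turns $\omega=\psi(\omega)$ into $\Xi_n(m)=x$. At a solution $m\in\mathbb C^+$ we have $\sin\theta=\Im m/|m|$ and $S=m^2\Xi_n'(m)$, and $\Re S>0$ by the formula above. Apply the inverse function theorem to both equations, and use uniqueness of their solutions at nonreal spectral parameters. It follows that $\Im\underline m(x)>0$ if and only if $\omega(0+)$ exists and lies in $\mathbb C^+$. In that case
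$$\omega(0+)=nx\,\underline m(x),\qquad P(0+)>0,\qquad\Theta(0+)=\mathcal N_n(x).$$
Since $|S|\le2$ and $n\sin^2\theta\le\min(n,N_0)\le d$, the first assertion follows.

Suppose $P(\eta_1)\ge10\eta_1$. By (A.2), $P\ge5\eta_1$ on $(0,\eta_1]$. The curve $\omega$ then has bounded hyperbolic length on this interval, so it converges in $\mathbb C^+$. By (A.1) and (A.2),
$$\mathcal N_n(x)\asymp\Theta(\eta_1)\asymp P(\eta_1)/\eta_1.$$

Suppose instead that $P(\eta_1)<10\eta_1$. We must show that $\mathcal N_n(x)\lesssim1$, and may assume it is positive. Let $\eta_*=P(0+)/15$, which is at most $\eta_1$ by (A.2). On $(0,\eta_*]$ we have $P\asymp P(0+)$. Since $N$ is nondecreasing,
$$\mathcal N_n(x)\asymp\Theta(\eta_*)\le N(\eta_*)P(\eta_*)/\eta_*\lesssim1.\qquad∎$$

**Lemma A.2.** *Under the hypotheses of Theorem 3.2(ii), there is a fixed interval $I\subset(0,\infty)$ such that the following holds for large $n$. Uniformly in $x\in I$ and $1\le K\le\log n$, the characteristic with $N_n=K$ satisfies*
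$$\sin\theta\asymp1,\qquad\ell_n\asymp K,\qquad|\bar u_k|\lesssim1/n.$$
*If $x,x'\in I$ and $|x-x'|\ge n^{1/J-1}$, then $|\bar u_k^\times|\lesssim1/(n|x-x'|)$.*

*Proof.* Locally uniformly on $\mathbb C^+$,
$$\Xi_n(m)\to\Xi(m)=-\frac1m+c\int\frac{\tau}{1+\tau m}\,dH(\tau).$$
Since $H\ne\delta_0$, the limiting law has positive density at some $x_0>0$ (Silverstein and Choi, 1995). So $\Xi(m_0)=x_0$ for some $m_0\in\mathbb C^+$. With $w=\tau m_0/(1+\tau m_0)$, taking imaginary parts gives $c\int|w|^2dH=1$. Hence
$$\Re\big(m_0^2\,\Xi'(m_0)\big)=2c\int(\Im w)^2dH>0.$$
By Rouché's theorem, there is a fixed interval $I$ around $x_0$ on which $\Im\underline m$, $|\underline m|$ and $|\underline m'|$ are of order one for large $n$.

Thus $P(0+)\asymp n$ and $|S(0+)|\asymp1$. By (A.2), for $\eta\le n/C$,
$$|S|\asymp1,\qquad\sin\theta\asymp1,\qquad\Im\omega\asymp n,\qquad\omega=\omega(0+)+O(\eta).$$
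By (A.1), $N\asymp\eta$ in this range. So the characteristic with $N_n=K$ has $\eta\asymp K$ and $\ell_n\asymp K$.

Whenever $|u|\le1/n$ and $k\le n$, we have $|1-nu|\le2|1-ku|$. Applied to $u_0$, this gives $|\bar u_k|\lesssim1/n$.

At $\eta=0$, the matrix $bR_0$ is diagonal with entries $\tau_im/(n(1+\tau_im))$, where $m=\underline m(x)$. Let $\tilde m$ be $\underline m(x')$ or its conjugate, according to the choice of $u^\times$. Subtracting $\Xi_n(\tilde m)=x'$ from $\Xi_n(m)=x$ gives
$$|1-nu_0^\times|=\frac{|m\tilde m|\,|x-x'|}{|m-\tilde m|}\gtrsim|x-x'|.$$
Passing to $\eta\asymp K$ changes $nu_0^\times$ by $O(K/n)=o(|x-x'|)$. Since $|u_0^\times|\le1/n$, the last assertion follows. ∎
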